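\documentclass[11pt,letterpaper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{coro}[lemma]{Corollary}
\newtheorem{theorem}[lemma]{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{exmp}[lemma]{Example}
\theoremstyle{remark}
\newtheorem{remark}[lemma]{Remark}
\numberwithin{equation}{section}
\newcommand{\HH}{\mathbb H}
\newcommand{\CP}{\mathbb{CP}^1}
\newcommand{\E}{\mathbb E}
\newcommand{\I}{\mathcal I}
\newcommand{\bG}{\mathbf G}
\newcommand{\Lloc}{L^1_{\rm loc}}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\Ran}{Ran}

\begin{document}

\title[Kinetic theory of the Manakov soliton gas]{Yang-Baxter maps, reflection maps, and the kinetic theory of the Manakov soliton gas}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a hydrodynamic limit for a dense gas of solitons of the focusing two-component Manakov system, on the line and on the half-line with mixed Dirichlet/Neumann conditions. Eigenvalues and polarizations are drawn from arbitrary bounded densities which vary on the macroscopic scale, and the phases are arbitrary. The limit is governed by two kinetic equations coupled through the Cartan matrix of type $A_2$. One describes the solitons, and the other describes excitations of their polarizations. We also determine the limit of the matrix $qq^*$. On the half-line both species are reflected specularly, and the limit does not depend on the choice of boundary conditions. The proof rests on the symplectic property of the Yang-Baxter maps and reflection maps.
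\end{abstract}

\maketitle

\section{Introduction}

When two solitons of the Manakov system
\begin{equation}\label{man}
iq_t=q_{xx}+2|q|^2q,\qquad q(x,t)\in\mathbb C^2,
\end{equation}
collide, their positions are shifted and their polarizations change. The change of polarization is a Yang-Baxter map \cite{APT,T}. On the half-line $x\ge0$, with
\begin{equation}\label{bc}
(I-U)q(0,t)=0,\qquad (I+U)q_x(0,t)=0
\end{equation}
for a Hermitian unitary matrix $U$, the collision with the boundary is a reflection map \cite{CZ}. Li and Caudrelier \cite{LC} proved that the reflection maps are symplectic, as Li had done for the Yang-Baxter maps. These results, like the long-time analysis in \cite{HLS}, concern a fixed number of solitons.

The collective behaviour of many solitons is the subject of the theory of soliton gases, which began with Zakharov \cite{Z}. For the scalar focusing NLS equation, El and Kamchatnov \cite{EK} proposed a kinetic equation for a dense gas; see \cite{ET,KT} for its spectral theory. Equations of the same type are the basis of generalized hydrodynamics \cite{BCDF,CDY}. They have been derived from the dynamics for hard rods \cite{BDS}, the box-ball system \cite{CS} and the Toda lattice \cite{A,AN}. Dense gases for KdV and mKdV are analysed in \cite{D,GG}. In these models a collision produces a shift that depends only on the two spectral parameters. For \eqref{man} the shift also depends on the polarizations, which are changed and correlated by all earlier collisions. In addition the Lax operator is not self-adjoint, and its eigenvalues fill a region of the plane. We know of no earlier derivation of a kinetic equation for a dense gas of vector solitons.

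Our goal is to give such a derivation from the exact $N$-soliton solutions, on space and time scales of order $N$. Write $z=\xi+i\eta$ and $\Gamma(z,w)=\log|(z-\bar w)/(z-w)|$. The limit involves two densities on the upper half-plane. The first, $f_1$, is the density of solitons. The second, $f_2$, counts excitations of the polarizations, which we call \emph{magnons}. Their spectral parameters are not eigenvalues of the Lax operator. The equations are
\begin{equation}\label{kin}
\begin{aligned}
&\partial_tf_k+\partial_x(v_kf_k)=0,\qquad k=1,2,\\
&2\eta\,(v_k(z)+4\xi)\,\delta_{k1}=\sum_{l=1}^2A_{kl}\int\Gamma(z,w)\,(v_k(z)-v_l(w))\,f_l(dw),
\end{aligned}
\end{equation}
where $A_{11}=A_{22}=2$ and $A_{12}=A_{21}=-1$. When $f_2=0$, the equations with $k=1$ are those of \cite{EK}. Our main result, Theorem \ref{main}, proves convergence to the unique solution of an integrated form of \eqref{kin} at all macroscopic times, and identifies the limit of $qq^*$. Apart from a bound on their densities, the initial polarization laws are unrestricted. The differential form is obtained for initial profiles made of finitely many homogeneous pieces. On the half-line we find that the total polarization of the gas is conserved to leading order, even when \eqref{bc} does not conserve it.

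Several ideas are taken from earlier work. Auxiliary species coupled by a Cartan matrix are familiar from the nested Bethe ansatz; see \cite{MBPC}, and \cite{BKI} for a classical magnet. Integrated forms of kinetic equations appear in \cite{DSY,HD}. The constrained energy problem goes back to \cite{LL}, and the removal of poles by Blaschke factors is standard \cite{KMM}. The invariance of the uniform measure under Yang-Baxter maps is used in \cite{KIP}. The new step concerns the polarizations. The symplectic property makes a certain degeneracy of matrix products superexponentially unlikely, so that it is absent out of equilibrium as well. A comparison principle in the spectral plane then yields the magnon equation, and the magnons never have to be located.

Section 2 collects the facts we need. In Section 3 we define the gas, study the limiting equations and state the main theorem. Section 4 treats the polarizations, and Section 5 completes the proof. We end with some open questions.

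\section{Preliminaries}

Throughout, $\HH$ is the upper half-plane, $\tau(z)=-\bar z$, $\eta_j=\operatorname{Im}\lambda_j$, $\|\cdot\|$ is the operator norm and $M^{-*}=(M^*)^{-1}$.

\subsection{Yang-Baxter maps and reflection maps}

For $\lambda\in\HH$ and a Hermitian projector $P$ of rank one, put
\[
b_\lambda(z)=\frac{z-\lambda}{z-\bar\lambda},\qquad g_{\lambda,P}(z)=I+(b_\lambda(z)-1)P .
\]
A \emph{word} is a product $W=\prod g_{\lambda_j,P_j}$ with distinct \emph{zeros} $\lambda_j$. It is a holomorphic contraction on $\HH$, it is unitary on $\mathbb R$, and
\[
W(z)=I-2iH(W)/z+O(z^{-2}),\qquad H(W)=\sum\eta_jP_j .
\]
Given distinct $\lambda_j$ and nonzero vectors $c_j$, $j\in S$, there is exactly one word $G_S$ with these zeros such that $G_S(\lambda_j)c_j=0$. It is built in any order by the rule
\begin{equation}\label{rec}
G_{S\cup j}=g_{\lambda_j,P}\,G_S,\qquad \Ran P=\mathbb C\,G_S(\lambda_j)c_j ,
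\end{equation}
and it is unique because the quotient of two such words has no poles. So the right factors of $G_T$ are the words $G_S$ with $S\subset T$. We write $B_S=\prod_{j\in S}b_{\lambda_j}=\det G_S$.

For $2\times2$ words let $\sigma(W)(z)=UW(\tau z)^*U$. This map reverses products and sends $g_{\lambda,P}$ to $g_{\tau\lambda,UPU}$. We identify projectors with points of $\CP$, which carries the Fubini-Study form $\omega$.

\begin{theorem}[{\cite[Theorems 2.2 and 3.4]{LC}}]\label{symp}
(a) If $\lambda_1\ne\lambda_2$, the equation $g_{\lambda_1,P_1}g_{\lambda_2,P_2}=g_{\lambda_2,\tilde P_2}g_{\lambda_1,\tilde P_1}$ defines a diffeomorphism $(P_1,P_2)\mapsto(\tilde P_1,\tilde P_2)$ which preserves $\eta_1\omega\oplus\eta_2\omega$.

(b) If $\lambda\notin i\mathbb R$, the equation $\sigma(g_{\lambda,P})g_{\lambda,P}=\sigma(g_{\tau\lambda,\tilde P})g_{\tau\lambda,\tilde P}$ defines a diffeomorphism $P\mapsto\tilde P$ which preserves $\omega$.
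\end{theorem}

Part (a) is due to Li. Call a random $2\times2$ word with given zeros \emph{uniform} if its projectors are independent and uniformly distributed. By (a), this property does not depend on the order of the zeros.

\subsection{Multi-soliton solutions}

Let $(\lambda_j,p_j,y_j)_{j\in\I}$ be a finite ordered list, with distinct $\lambda_j\in\HH$, unit vectors $p_j\in\mathbb C^2$ and $y_j\in\mathbb R$. Put $P_j=p_jp_j^*$ and $g_j=g_{\lambda_j,P_j}$. Let $L_j=\prod_{i<j}g_i$ and $R_j=\prod_{i>j}g_i$, with indices increasing from left to right, and define
\begin{equation}\label{cj}
c_j=e^{2\eta_jy_j}B_{\{i<j\}}(\lambda_j)\,R_j(\lambda_j)^{-1}p_j .
\end{equation}
Then $G_{\{i>j\}}=R_j$ and $G_\I=L_jg_jR_j$. Let $\theta(z)=zx+2z^2t$ and $\theta_j=\theta(\lambda_j)$. Let $\bG(x,t;z)$ be the $3\times3$ word which annihilates $\mathbf c_j=(e^{-i\theta_j},e^{i\theta_j}c_j)^T$ at $\lambda_j$ for each $j$. By the dressing method \cite{TU},
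\begin{equation}\label{dress}
4H(\bG)=\begin{pmatrix}*&q^*\\ q&\int_x^\infty qq^*\,dx'\end{pmatrix},
\end{equation}
where $q$ is a multi-soliton solution of \eqref{man}. If $\mathbf M$ denotes the last two columns of $\bG$, then $e^{i\theta}\mathbf M$ is the Jost solution of the Lax equation which decays as $x\to+\infty$. When the $y_j$ increase and are far apart, the $j$-th soliton at $t=0$ has position $y_j$ and polarization $p_j$.

\begin{lemma}\label{mirror}
The list $(\tau\lambda_j,Up_j,-y_j)$, taken in reverse order, gives the solution $Uq(-x,t)$. In particular, if the two lists coincide, then $q$ satisfies \eqref{bc}.
\end{lemma}

\begin{proof}
This is the mirror construction of \cite{CZ} in our coordinates. Let $\mathbf D=\diag(B_\I,G_\I)$. Since $\mathbf D(\lambda_j)\mathbf c_j=0$, the function $\mathbf D\bG^{-1}$ is holomorphic in $\HH$ with determinant $B_\I$, so it is a word. The row vector
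\[
a_j^*=\big(-e^{i\theta_j},\ e^{-i\theta_j-2\eta_jy_j}B_{\{i>j\}}(\lambda_j)\,p_j^*L_j(\lambda_j)^{-1}\big)
\]
satisfies $a_j^*\mathbf D(\lambda_j)=0$ and $a_j^*\mathbf D'(\lambda_j)\mathbf c_j=0$. Hence it annihilates $\mathbf D\bG^{-1}$ at $\lambda_j$. With $\mathbf U=\diag(-1,U)$, the word $\mathbf U\,(\mathbf D\bG^{-1})(-x,t;\tau z)^*\,\mathbf U$ therefore annihilates $\mathbf Ua_j(-x,t)$ at $\tau\lambda_j$. This is the vector $\mathbf c_j$ of the new list. Now apply \eqref{dress}.
\end{proof}

\subsection{Green potentials}

Let $\Gamma\mu=\int\Gamma(\cdot,w)\mu(dw)$, so that $-\Delta\Gamma\mu=2\pi\mu$. We use the following standard facts \cite{La,Ho}.
\begin{itemize}
\item A nonnegative superharmonic function below a Green potential is a Green potential, of no greater mass. A subharmonic function below a Green potential is nonpositive.
\item If $0\le\mu\le\nu$ and $\Gamma\nu$ is continuous, then so is $\Gamma\mu$.
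\item The energy $\int\Gamma\mu\,d\mu$ is positive definite on signed measures of finite energy.
\item A sequence of subharmonic functions with positive parts bounded in $\Lloc$ either tends to $-\infty$ or has a subsequence converging in $\Lloc$ to a subharmonic function. If $w_N\to w$ in $\Lloc$ and $w$ is continuous, then $w_N\le w+o(1)$ uniformly on compact sets (Hartogs' lemma).
\end{itemize}

Put $\rho(M)=\log(\|M\|\|M^{-1}\|)$. For $2\times2$ matrices, $\rho(M)=2\log\|M\|-\log|\det M|$. Moreover $d_{ab}=\rho(M_aM_b^{-1})$ is the distance between the points of hyperbolic $3$-space defined by $M_a$ and $M_b$. So there is an absolute constant $C$ with
\begin{equation}\label{four}
d_{12}+d_{34}\le\max(d_{13}+d_{24},\,d_{14}+d_{23})+C .
\end{equation}

For a function $u$ on $\HH$, write $\langle u\rangle_R=\frac R\pi\int_0^\pi u(Re^{i\vartheta})\sin\vartheta\,d\vartheta$. A Fourier expansion gives $\langle\Gamma(\cdot,w)\rangle_R=\operatorname{Im}w\cdot\min(1,R^2/|w|^2)$. Hence $\Gamma\mu\le\Gamma\nu$ implies $\int\eta\,d\mu\le\int\eta\,d\nu$ for positive measures. If $\mu$ is signed and $\int\eta\,d|\mu|<\infty$, approximation by compactly supported measures gives
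\begin{equation}\label{infty}
\langle\Gamma\mu\rangle_R\to\int\eta\,d\mu,\qquad \langle|\Gamma\mu|\rangle_R\to\Big|\int\eta\,d\mu\Big|\qquad(R\to\infty).
\end{equation}

\begin{lemma}\label{semi}
Let $W,W'$ be words with zeros in $|z|<R$, and let $\Psi=WW'^{-1}$. The difference $d$ between the largest and the smallest eigenvalue of $H(W)-H(W')$ is at most $\langle\rho(\Psi)\rangle_R$.
\end{lemma}

\begin{proof}
The function $\rho(\Psi)$ is bounded and subharmonic on $\HH\cap\{|z|>R\}$ and vanishes on $\mathbb R$. At $z=i\eta$ it equals $2d/\eta+O(\eta^{-2})$. The bounded harmonic function with the same boundary values equals $2\langle\rho(\Psi)\rangle_R/\eta+O(\eta^{-2})$ there.
\end{proof}

\section{The soliton gas and its kinetic equations}

On the line we take $\I=\{1,\dots,N\}$, with macroscopic labels $s\in[s_-,1]$, $s_-=0$. We make the following assumptions.

\smallskip\noindent
$\underline{(A1)}$ The pairs $(\lambda_j,P_j)$, $1\le j\le N$, are independent with laws $\pi_{j/N}$. Here $\pi_s$ is a probability measure on $K\times\CP$, where $K=\tau K$ is a compact subset of $\HH$. Its density is bounded uniformly in $s$, and $s\mapsto\pi_s$ is piecewise continuous in the weak topology. The phases of the $p_j$ are arbitrary.

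\smallskip\noindent
$\underline{(A2)}$ $y_j=NY(j/N)$, where $Y$ is continuous.

\smallskip
On the half-line we also assume $Y(0)=0$. We take $\I=\{\pm1,\dots,\pm N\}$, $s_-=-1$, and $(\lambda_{-j},p_{-j},y_{-j})=(\tau\lambda_j,Up_j,-y_j)$. We extend $\pi_s$ and $Y$ accordingly. By Lemma \ref{mirror}, $q$ satisfies \eqref{bc}.

Let $\nu_{1,s}$ be the law of $\lambda$ under $\pi_s$. The initial magnon distribution $\nu_{2,s}$ is defined by a Lyapunov exponent.

\begin{lemma}\label{lyap}
(a) For independent factors $h_i$ with law $\pi_s$, the limit of $-\frac1m\E\log\|h_1\cdots h_m(z)\|$ exists. It is continuous in $z$, and jointly continuous in $(s,z)$ on each piece of the profile. It is the potential of a measure $\nu_{2,s}$ with $2\Gamma\nu_{2,s}\le\Gamma\nu_{1,s}$.

(b) Uniformly over intervals $J\subset[0,1]$, and locally uniformly in $z$,
\begin{equation}\label{lln}
\E\Big|\frac1N\log\Big\|\prod_{j/N\in J}g_j(z)\Big\|+\int_J\Gamma\nu_{2,s}(z)\,ds\Big|\to0 .
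\end{equation}
\end{lemma}

\begin{proof}
Let $z$ range over a compact set, so that $|b_\lambda(z)-1|$ is bounded below. For unit vectors $a,a'$, the number $a^*g_{\lambda,P}(z)a'$ is an affine function of $P$. Its modulus is at most $1$, and its supremum is bounded below. So $\E\log|a^*g_j(z)a'|\ge-C$. Choosing for $a,a'$ the top singular vectors of matrices $M,M'$ independent of $g_j$, we get
\[
\E\log\|Mg_jM'\|\ge\E\log\|M\|+\E\log\|M'\|-C .
\]
Cut a product of $n$ factors into blocks of length $m$ separated by single factors. Let $X$ be the logarithm of its norm, and $X'$ the sum of the same quantities over the blocks. Then $X\le X'$ and $\E(X'-X)\le C(1+n/m)$. The terms of $X'$ are independent and are dominated by sums of $m$ variables $\Gamma(z,\lambda_j)$, which have bounded second moments. Their expectations are continuous in $z$ and in the laws. Apply the law of large numbers to $X'$, and then let $m\to\infty$. This gives the existence and local uniformity of the limit in (a), and it gives (b). The limit is superharmonic. It lies between $0$ and $\frac12\Gamma\nu_{1,s}$, because $|\det M|^{1/2}\le\|M\|\le1$ for our products.
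\end{proof}

Note that $\nu_{k,-s}=\tau_*\nu_{k,s}$ on the half-line. Put $\mu_k^s=\int_s^1\nu_{k,r}\,dr$ and $\nu_k=\mu_k^{s_-}$, and define
\begin{equation}\label{phis}
\phi_1^s=2\eta\,Y(s)+\Gamma(2\mu_1^s-\mu_2^s),\qquad \phi_2^s=\Gamma(2\mu_2^s-\mu_1^s).
\end{equation}
By Lemma \ref{lyap}, $\phi_2^s$ is nondecreasing in $s$. Our last assumption is the following.

\smallskip\noindent
$\underline{(A3)}$ For every $z\in K$, $\phi_1^s(z)$ is strictly increasing in $s$.

\smallskip
This holds if $Y$ is piecewise $C^1$ and $2\eta Y'(s)>\Gamma(2\nu_{1,s}-\nu_{2,s})$ on $K$. It is the analogue of the condition in \cite{ET} that the density lies below that of a condensate. It is not a smallness condition.

\begin{definition}\label{state}
A \emph{hydrodynamic state} at $(x,t)$ is a pair of measures $0\le\mu_k\le\nu_k$ such that the functions
\[
\phi_1=2\eta(x+4\xi t)+\Gamma(2\mu_1-\mu_2),\qquad \phi_2=\Gamma(2\mu_2-\mu_1)
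\]
satisfy, in the sense of measures,
\begin{equation}\label{hyd}
(\phi_k^s-\phi_k)\,(\mu_k-\mu_k^s)\ge0\qquad\text{for all }s\text{ and }k=1,2 .
\end{equation}
\end{definition}

The measure $\mu_k$ describes the particles of species $k$ to the right of $x$. Condition \eqref{hyd} says that a particle with label $s$ and spectral parameter $z$ is to the right of $x$ when $\phi_k^s(z)>\phi_k(z)$.

\begin{prop}\label{exist}
(a) For each $(x,t)$ there is exactly one hydrodynamic state $\mu_k(x,t)$. We have $\mu_k(Y(s),0)=\mu_k^s$, and
\begin{equation}\label{mu1}
\mu_1(dz)=\int\mathbf 1\{\phi_1^s(z)>\phi_1(z)\}\,\nu_{1,s}(dz)\,ds .
\end{equation}

(b) The functions $\phi_1,\phi_2$ are nondecreasing in $x$.

(c) On the half-line, $\mu_k(-x,t)=\nu_k-\tau_*\mu_k(x,t)$.
\end{prop}

\begin{proof}
(a) Let $m_k=\nu_{k,s}(dz)\,ds$. For functions $0\le\chi_k(s,z)\le1$, let $\mu_k$ be the $z$-marginal of $\chi_km_k$, and consider
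\[
\frac12\sum_{k,l}A_{kl}\int\Gamma\mu_k\,d\mu_l+\int2\eta(x+4\xi t)\,d\mu_1-\sum_k\int\phi_k^s(z)\,\chi_k\,dm_k .
\]
The $m_k$ are finite and the potentials $\Gamma\nu_k$ are bounded. So this functional is convex and continuous on $L^2(m_1)\times L^2(m_2)$, and it has a minimizer. Its gradient is $\phi_k-\phi_k^s$. Thus $\chi_k=1$ where $\phi_k^s>\phi_k$, and $\chi_k=0$ where $\phi_k^s<\phi_k$. Monotonicity in $s$ gives \eqref{hyd}. By (A1) and (A3),
\begin{equation}\label{null}
m_1\{(s,z):\phi_1^s(z)=\phi_1(z)\}=0,
\end{equation}
which gives \eqref{mu1}.

Next take two states, possibly at different points, and denote their difference by $\delta$. We claim that
\begin{equation}\label{mono}
\delta\phi_k\,\delta\mu_k\le0 .
\end{equation}
By continuity in $s$, the set $\{\phi_k<\phi_k'\}$ is covered by $\{\phi_k<\phi_k^{s_-}\}$, $\{\phi_k'>\phi_k^1\}$, and the sets $\{\phi_k<\phi_k^s<\phi_k'\}$ with $s$ rational. On each of them \eqref{hyd} gives $\mu_k\ge\mu_k'$, which proves the claim. For two states at the same point, integrating \eqref{mono} gives $\sum A_{kl}\int\Gamma\delta\mu_k\,d\delta\mu_l\le0$. Hence $\delta\mu=0$. Finally, $(\mu_1^s,\mu_2^s)$ satisfies \eqref{hyd} at $(Y(s),0)$.

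(b) Let $\delta x>0$ and $\delta t=0$. Let $w$ be the sum of the negative parts of $\delta\phi_1$ and $\delta\phi_2$. It is continuous and at most $3\Gamma(\nu_1+\nu_2)$, so it suffices to show that it is subharmonic. The local sub-mean inequality is trivial where $w=0$. Suppose that $\delta\phi_1(z_0)<0$; the other case is symmetric. Put $a=1,\frac12$ or $0$ according as $\delta\phi_2(z_0)$ is negative, zero or positive. Then $w\ge-\delta\phi_1-a\,\delta\phi_2$, with equality at $z_0$. The Laplacian of the right side is $2\pi[(2-a)\delta\mu_1+(2a-1)\delta\mu_2]$, which is nonnegative near $z_0$ by \eqref{mono}.

(c) We have $\mu_k^{-s}=\nu_k-\tau_*\mu_k^s$. So $\nu_k-\tau_*\mu_k(x,t)$ is a state at $(-x,t)$, and uniqueness applies.
\end{proof}

\begin{prop}\label{kinetic}
Suppose that $\pi_s$ is piecewise constant and $Y$ is piecewise linear. Then $f_k=-\partial_x\mu_k\ge0$ and $J_k=\partial_t\mu_k$ are measures for almost every $(x,t)$. They satisfy $\partial_tf_k+\partial_xJ_k=0$ in the sense of distributions, and
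\begin{equation}\label{eos}
\Big(2\eta\,\delta_{k1}-\sum_lA_{kl}\Gamma f_l\Big)J_k+\Big(8\xi\eta\,\delta_{k1}+\sum_lA_{kl}\Gamma J_l\Big)f_k=0 .
\end{equation}
The potentials here belong to the Dirichlet space of $\HH$. With $J_k=v_kf_k$, these are the equations \eqref{kin}.
\end{prop}

\begin{proof}
The density $d\mu_k^s/d\nu_k$ is piecewise linear in $s$ with bounded slopes. The function $\phi_k^s$ is piecewise linear in $s$, and its slopes are continuous in $z$. For $k=1$ they are positive on $K$ by (A3). For $k=2$ the slope is the gap between the two Lyapunov exponents of $\pi_s$. It is positive by Furstenberg's theorem \cite{F}, since the normalized matrices generate a noncompact group which preserves no finite set of lines. So \eqref{hyd} says that $\mu_k=F_k(z,\phi_k)\nu_k$, where $F_k(z,\cdot)$ is nonincreasing, piecewise linear, and Lipschitz locally uniformly in $z$.

Integrating \eqref{mono} bounds the energy of $\delta\mu$ by $|\int2\eta(\delta x+4\xi\,\delta t)\,d\delta\mu_1|$. As $\mu_1$ is carried by $K$, it follows that $\Gamma\mu_l$ is a Lipschitz function of $(x,t)$ with values in the Dirichlet space. This Hilbert space embeds in $L^1(\nu_k)$, because $\nu_k$ has finite energy. Hence $\phi_k(\cdot,\cdot\,;z)\in W^{1,1}_{\rm loc}$ for $\nu_k$-almost every $z$. The chain rule gives $f_k=-F_k'\,\partial_x\phi_k\,\nu_k$ and $J_k=F_k'\,\partial_t\phi_k\,\nu_k$. So $J_k\,\partial_x\phi_k+f_k\,\partial_t\phi_k=0$, which is \eqref{eos}. The sign of $f_k$ follows from Proposition \ref{exist}(b).
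\end{proof}

To describe the polarization of the field, we put
\begin{gather*}
\ell(x,t)=\int\eta\,d(\mu_1-2\mu_2),\qquad \ell^s=\int\eta\,d(\mu_1^s-2\mu_2^s),\\
h^s=\int_s^1\!\!\int\operatorname{Im}\lambda\,\big(P-\tfrac12I\big)\,d\pi_r\,dr .
\end{gather*}

\begin{theorem}\label{main}
Assume (A1)--(A3). Fix $x,t\in\mathbb R$, with $x\ge0$ in the case of the half-line, and let $\mu_k=\mu_k(x,t)$. As $N\to\infty$, the following limits hold in probability.

(a) In $\Lloc(\HH)$, the Jost solution satisfies
\[
\frac1N\log\|\Lambda^2\mathbf M(Nx,Nt;\cdot)\|\to-\Gamma\mu_1,\qquad \frac1N\log\|\mathbf M(Nx,Nt;\cdot)\|\to-\Gamma\mu_2 .
\]

(b) There is a label $s$ with $\ell^s=\ell(x,t)$, and for any such label
\[
\frac1N\int_{Nx}^\infty qq^*(x',Nt)\,dx'\to2\Big(\int\eta\,d\mu_1\Big)I+4h^s .
\]
\end{theorem}

So the macroscopic intensity is $4\int\eta\,df_1$. The traceless part of $\int_x^\infty qq^*$ remains on the curve $s\mapsto4h^s$ traced by the initial data, and the two kinetic equations determine its position on this curve.

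\begin{exmp}
Suppose that $P$ is uniform and independent of $\lambda$ under each $\pi_s$. For a unit vector $a$, the mean over $P$ of $\log(|g_{\lambda,P}(z)a|^2/|b_\lambda(z)|)$ is $Q(z,\lambda)=\Gamma\coth\Gamma-1$, and $\eta^2\Delta Q=2Q$ away from $\lambda$. It follows that $\phi_2=-\int Q\,d\mu_1$ and $\mu_2=-\phi_2\,d\xi\,d\eta/(2\pi\eta^2)$ at all $(x,t)$. The magnons can then be eliminated. What remains is the equation of \cite{EK} with the kernel $2\Gamma$ replaced by $\frac32\Gamma+\frac12Q$.
\end{exmp}

\section{The limit at the level of polarizations}

In this section we find the limit of the word $G_S$ for a macroscopic set $S$. This word is obtained from the initial one by up to order $N^2$ Yang-Baxter maps and reflection maps. Let $I_s=\{j\in\I:j\ge sN\}$. Call $S\subset\I$ \emph{admissible} if it is determined by the $\lambda_j$ and, on the half-line, contains no pair $\{j,-j\}$.

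\begin{lemma}\label{dens}
Let $W$ be a uniform word, and let $z_1,\dots,z_m\in\HH$ be distinct points which are not zeros of $W$. Let $a_1,\dots,a_m$ be uniform unit vectors, independent of each other and of $W$. Then the lines spanned by the vectors $W(z_i)a_i$ have a joint density on $(\CP)^m$ bounded by a constant which depends only on the $z_i$.
\end{lemma}

\begin{proof}
Let $V=h_1\cdots h_m$ be an independent uniform word with zeros $z_1,\dots,z_m$. We have $\Ran V(z_i)=h_1(z_i)\cdots h_{i-1}(z_i)\Ran h_i(z_i)$, and $\Ran h_i(z_i)$ is uniform given the earlier factors. So the joint density of the lines $\Ran V(z_i)$ lies between $C^{-1}$ and $C$, where $C$ depends only on the $z_i$. Refactorize $WV=V'W'$. By Theorem \ref{symp}(a), $V'$ is uniform, and $\Ran V'(z_i)=W(z_i)\Ran V(z_i)$. The required density is therefore at most $C^2$.
\end{proof}

\begin{prop}\label{add}
If $S$ is admissible, or if $S=I_s$, then in probability in $\Lloc(\HH)$,
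\begin{equation}\label{additive}
\frac1N\big(\log\|G_S\|+\log\|G_\I G_S^{-1}\|-\log\|G_\I\|\big)\to0 .
\end{equation}
Moreover, the convergence in \eqref{lln} holds in probability in $\Lloc$, uniformly over all intervals $J\subset[s_-,1]$.
\end{prop}

\begin{proof}
Let $\mathbb P_0$ be the law under which the $(\lambda_j,P_j)$ are independent and uniform on $K\times\CP$. By (A1), the true law is at most $C_1^N\mathbb P_0$.

Consider first the line. Under $\mathbb P_0$, and given the $\lambda_j$, Theorem \ref{symp}(a) shows that $G_\I=W_1W_2$, where $W_1$ and $W_2=G_S$ are independent uniform words. Let $D=\log(\|W_1\|\|W_2\|/\|W_1W_2\|)\ge0$. Take $z_i,a_i$ as in Lemma \ref{dens}. Given the words, with probability at least $2^{-m}$ we have $|W_2(z_i)a_i|\ge\|W_2(z_i)\|/\sqrt2$ for all $i$. If also $D(z_i)>\varepsilon N$, then the direction of $W_2(z_i)a_i$ has a component at most $\sqrt2e^{-\varepsilon N}$ along the top right singular vector of $W_1(z_i)$. This confines it to a cap of measure $2e^{-2\varepsilon N}$. By Lemma \ref{dens},
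\begin{equation}\label{super}
\mathbb P_0\big(D(z_i)>\varepsilon N\text{ for all }i\big)\le C(z_1,\dots,z_m)\,e^{-2m\varepsilon N}.
\end{equation}
Choose $m$ with $2m\varepsilon>\log C_1$. Then the true probability of this event tends to zero. Integrating over $z_1,\dots,z_m$ in a compact set, we see that the $m$-th moment of the area of $\{D>\varepsilon N\}$ in that set tends to zero. Since $D/N\le\frac1N\sum\Gamma(\cdot,\lambda_j)$ is bounded in $L^2_{\rm loc}$, this proves \eqref{additive}.

On the half-line, enlarge an admissible $S$ to a set $T$ with exactly one index from each pair. The two operations in Theorem \ref{symp}, with (a) applied symmetrically on both sides of the middle, generate all signed reorderings of $\sigma(g_1\cdots g_N)\,g_1\cdots g_N$. Hence $G_\I=\sigma(W)W$ with $W=G_T$, and $W$ is uniform under $\mathbb P_0$. The argument above applies to $W=W_1G_S$. For the junction of $\sigma(W)$ and $W$, use
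\[
(Ua')^*\sigma(W)(z)W(z)a=(W(\tau z)a')^*\,U\,W(z)a
\]
and Lemma \ref{dens} at the $2m$ points $z_i,\tau z_i$. This gives \eqref{super} for that junction too. Thus
\[
\log\|G_\I\|=\log\|\sigma(W)\|+\log\|W_1\|+\log\|G_S\|+o(N),
\]
and \eqref{additive} follows by submultiplicativity.

Taking $T=\{j>0\}$ and using \eqref{lln}, we get $\frac1N\log\|G_\I\|\to-\Gamma\nu_2$. For an interval $J$, the upper bound in \eqref{lln} follows by cutting $J$ at $0$. The lower bound follows from the upper bounds for the two complementary intervals. This also gives \eqref{additive} for $I_s$.
\end{proof}

We next need information at the eigenvalues themselves. We write $a_j\approx a_j'$ if, for every $\varepsilon>0$, the fraction of indices with $|a_j-a_j'|>\varepsilon$ tends to zero. In such relations all functions of $z$ are evaluated at $\lambda_j$.

\begin{lemma}\label{point}
In probability,
\begin{equation}\label{three}
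\begin{gathered}
\frac1N\log|B_{\I\setminus j}|\approx-\Gamma\nu_1,\qquad \frac1N\log|c_j|\approx\phi_1^{j/N}-\Gamma\nu_1,\\
\frac1N\log\frac{|G_{\I\setminus j}\,c_j|}{|c_j|}\approx-\Gamma(\nu_1-\nu_2).
\end{gathered}
\end{equation}
\end{lemma}

\begin{proof}
The first relation is the law of large numbers, applied given $\lambda_j$. The same holds for $B_{\{i<j\}}$.

Refactorize $L_jg_j=g_{\lambda_j,p'p'^*}L'$, so that $G_{\I\setminus j}=L'R_j$. At $\lambda_j$ we have $L'p_j\in\mathbb Cp'$ and $p'^*L_j\in\mathbb Cp_j^*$. Also $p'^*L_jp_j=p'^*L'p_j$ identically in $z$. Hence $|L'p_j|=1/|L_j^{-*}p_j|$, and by \eqref{cj},
\[
|c_j|\,/\,|G_{\I\setminus j}\,c_j|=|R_j^{-1}p_j|\;|L_j^{-*}p_j| .
\]
It therefore suffices to prove, with $s=j/N$, that
\begin{equation}\label{two}
\begin{aligned}
\tfrac1N\log|R_j^{-1}p_j|&\approx\Gamma(\mu_1^s-\mu_2^s),\\
\tfrac1N\log|L_j^{-*}p_j|&\approx\Gamma(\nu_1-\nu_2)-\Gamma(\mu_1^s-\mu_2^s).
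\end{aligned}
\end{equation}
Recall that $\|M^{-1}\|=\|M\|/|\det M|$. On the line, $(\lambda_j,P_j)$ has a bounded density and is independent of $L_j$ and $R_j$. So $\lambda_j$ is a typical point for the convergence in Proposition \ref{add}, and $p_j$ is expanded at the maximal rate with probability $1-o(1)$. This proves \eqref{two}.

On the half-line the mirror symmetry exchanges the two statements, so we may take $j>0$. Only the second statement needs a new argument. Here $L_j=Vg_{-j}V'$, with $V,V'$ independent of $(\lambda_j,P_j)$. At $\lambda_j$ we have $g_{-j}^{-*}=I+\beta UP_jU$. After discarding an event of arbitrarily small probability, on which $\lambda_j$ is near $i\mathbb R$, the number $\beta$ lies in a compact subset of $\mathbb C\setminus\{0,-1\}$. We must show that $|a^*(I+\beta Upp^*U)Mp|\ge e^{-\varepsilon N}$ outside a set of unit vectors $p$ of measure $o(1)$, uniformly for $|a|=\|M\|=1$. By compactness it suffices to show that the polynomial $a^*(|p|^2I+\beta Upp^*U)Mp$ is never identically zero. If it were, its coefficients with respect to $\bar p$ would give
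\[
(a^*Mp)\,p+\beta\,(a^*Up)\,UMp=0\qquad\text{for all }p .
\]
Then $UM$ would be a nonzero scalar, and $(1+\beta)a^*Up$ would vanish identically. This is impossible.
\end{proof}

Now fix an admissible $S=S_N$ such that $\frac1N\sum_{j\in S}\delta_{\lambda_j}$ converges in probability to a deterministic measure $\mu_1$. To prove a limit in probability, it is enough to prove it almost surely along a subsequence of any given subsequence. So we may fix a realization for which all the limits above hold, for $S$ and for $I_s$ with $s$ rational, together with the law of large numbers for $(j/N,\lambda_j,P_j)$. Passing to a further subsequence, we may assume that
\[
\frac1N\log\|G_S\|\to-\Gamma\hat\mu_2\quad\text{in }\Lloc
\]
for some measure $\hat\mu_2$. Put $\hat\phi_2=\Gamma(2\hat\mu_2-\mu_1)$ and $\hat\ell=\int\eta\,d(\mu_1-2\hat\mu_2)$.

\begin{prop}\label{pol}
(a) We have $0\le\hat\mu_2\le\nu_2$, and
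\begin{equation}\label{edge}
\begin{gathered}
\frac1N\log\frac{|G_{S\setminus j}\,c_j|}{|c_j|}\approx-\Gamma(\mu_1-\hat\mu_2),\\
\frac1N\log|B_{\I\setminus(S\cup j)}|\approx-\Gamma(\nu_1-\mu_1).
\end{gathered}
\end{equation}
The same holds for $I_s$, with $\mu_1^s,\mu_2^s$ in place of $\mu_1,\hat\mu_2$.

(b) The pair $(\hat\mu_2,\hat\phi_2)$ satisfies \eqref{hyd} with $k=2$.

(c) There is a label $s$ with $\ell^s=\hat\ell$. For any such label, the traceless part of $H(G_S)/N$ converges to $h^s$.
\end{prop}

\begin{proof}
(a) By \eqref{additive}, $\frac1N\log\|G_\I G_S^{-1}\|\to-\Gamma(\nu_2-\hat\mu_2)$. This limit is subharmonic, so $\hat\mu_2\le\nu_2$, and all the potentials involved are continuous. The words $W_2=G_{S\setminus j}$ and $W_1=G_{\I\setminus j}W_2^{-1}$ differ from $G_S$ and $G_\I G_S^{-1}$ by at most two simple factors or their inverses. By Hartogs' lemma, uniformly in $j$ and on $K$,
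\begin{align*}
\tfrac1N\log\|W_2\|&\le-\Gamma\hat\mu_2+o(1),& \tfrac1N\log\|W_1\|&\le-\Gamma(\nu_2-\hat\mu_2)+o(1),\\
\tfrac1N\log|\det W_2|&\le-\Gamma\mu_1+o(1),& \tfrac1N\log|\det W_1|&\le-\Gamma(\nu_1-\mu_1)+o(1).
\end{align*}
By the first relation in \eqref{three}, both determinant bounds are sharp at $\lambda_j$ in the sense of $\approx$. Since $|Wc|\ge|c|\,|\det W|/\|W\|$, the word $W_2$ contracts any vector at a rate at most $\Gamma(\mu_1-\hat\mu_2)$. Likewise $W_1$ contracts at a rate at most $\Gamma(\nu_1-\nu_2)-\Gamma(\mu_1-\hat\mu_2)$. By the last relation in \eqref{three}, $W_1W_2$ contracts $c_j$ at the sum of these rates. So both rates are attained. The proof for $I_s$ is the same.

(b) By continuity we may take $s$ rational. Let $\Psi=G_SG_{I_s}^{-1}$. Apply \eqref{four} to $G_S$, $G_{I_s}$, $I$ and $G_\I$, and use \eqref{additive} for both sets. Together with the triangle inequality, this gives $\rho(\Psi)=|\rho(G_S)-\rho(G_{I_s})|+o(N)$. Hence, in $\Lloc$,
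\begin{equation}\label{dist}
\frac1N\rho(\Psi)\to|\phi_2^s-\hat\phi_2|,\qquad \frac1N\log\|\Psi\|\to\max(u,u'),
\end{equation}
where
\[
u=\Gamma(\mu_2^s-\hat\mu_2),\qquad u'=\Gamma(\mu_1^s-\mu_2^s)-\Gamma(\mu_1-\hat\mu_2),\qquad u-u'=\phi_2^s-\hat\phi_2 .
\]
Any point where $\phi_2^s>\hat\phi_2$ lies in a disc $D$ with $\sup_Du'<\inf_Du$. We claim that $u$ is subharmonic in $D$.

The poles of $\Psi$ in $\HH$ are simple and lie at the $\lambda_j$ with $j\in I_s\setminus S$. By \eqref{rec}, the residue at $\lambda_j$ has norm $2\eta_j|G_Sc_j|/|G_{I_s\setminus j}\,c_j|$. By (a), this is $\exp(Nu'(\lambda_j)+o(N))$, uniformly outside a set $\mathcal E$ of $o(N)$ indices. Multiply $\Psi$ by $B_{\mathcal E}$, which removes the exceptional poles and does not change the second limit in \eqref{dist}. Then subtract the principal parts at the remaining poles in $D$. The result $\Phi$ is holomorphic in $D$. At distance at least $1/N$ from the poles, the subtracted terms are at most $\exp(N\sup_Du'+o(N))$. So $\frac1N\log\|\Phi\|\to u$ in measure on $D$. These functions are subharmonic, and their positive parts are bounded in $L^1(D)$ because $\|\Psi\|\le1/|B_\I|$. This proves the claim.

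Thus $\hat\mu_2\ge\mu_2^s$ on $\{\phi_2^s>\hat\phi_2\}$. Exchanging the roles of $S$ and $I_s$ gives the reverse inequality on $\{\phi_2^s<\hat\phi_2\}$.

(c) By \eqref{additive}, $\phi_2^{s_-}\le\hat\phi_2\le0$. So $0=\ell^1\le\hat\ell\le\ell^{s_-}$ by \eqref{infty}, and the label exists by continuity. For rational $s$, apply Lemma \ref{semi} to $\Psi$ and average over $R\in[R_1,2R_1]$, with $R_1$ large. Since $\rho(\Psi)/N$ is bounded for $|z|\ge R_1$, we may let $N\to\infty$ using \eqref{dist}, and then $R_1\to\infty$ using \eqref{infty}. The traceless part of $H(G_{I_s})/N$ tends to $h^s$. So every limit point $h$ of the traceless part of $H(G_S)/N$ satisfies $2\|h-h^s\|\le|\hat\ell-\ell^s|$. By continuity this holds for all $s$.
\end{proof}

\section{The limit for the Manakov system}

If the solitons in $S$ were far to the right of $x$ and all others far to the left, then $\bG$ would be close to $\bG_S=\diag(B_{\I\setminus S},G_S)$. The next lemma shows that a weak form of this remains true in a dense gas. It involves no randomness and no information on phases. Put
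\[
r_j=\frac{|e^{i\theta_j}G_{S\setminus j}(\lambda_j)c_j|}{|e^{-i\theta_j}B_{\I\setminus(S\cup j)}(\lambda_j)|}.
\]

\begin{lemma}\label{rh}
Suppose that $|\lambda_i-\lambda_j|\ge N^{-2}$ for $i\ne j$. Let $\mathcal E\subset\I$ be such that $r_j\ge N^5$ for $j\in S\setminus\mathcal E$ and $r_j\le N^{-5}$ for $j\notin S\cup\mathcal E$. If $N$ is large, then $\|\bG\bG_S^{-1}\|\le2/|B_{\mathcal E}|$ on $\HH$ outside the discs $D_j=\{|b_{\lambda_j}|<N^{-3}\}$.
\end{lemma}

\begin{proof}
The discs are disjoint. Let $\Phi=B_{\mathcal E}\,\bG\bG_S^{-1}$. Its poles in $\HH$ are among the $\lambda_j$ with $j\notin\mathcal E$. For such $j$, write $\bG_S=g_{\lambda_j,ee^*}\bG'$, where $\bG'=\diag(B_{\I\setminus(S\cup j)},G_{S\setminus j})$. The vector $\bG'(\lambda_j)\mathbf c_j$ is proportional to $e+\kappa e'$. Here $e$ and $e'$ are unit vectors in the two different blocks, and $|\kappa|=\min(r_j,1/r_j)\le N^{-5}$.

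The function $\Phi\,g_{\lambda_j,ee^*}$ is holomorphic in $D_j$ and annihilates $e+\kappa e'$ at $\lambda_j$. So $\Phi e'$ is holomorphic in $D_j$, and so is $\Phi-Z_j/b_{\lambda_j}$, where $Z_j=-\kappa\,(\Phi e')(\lambda_j)\,e^*$. Let $M<\infty$ be the supremum of $\|\Phi\|$ outside the discs. The maximum principle in $D_j$ gives $\|Z_j\|\le N^{-5}M$.

The function $\Phi-\sum Z_j/b_{\lambda_j}$ is bounded and holomorphic in $\HH$, and $\Phi$ is unitary on $\mathbb R$. A second use of the maximum principle gives $M\le1+2N\cdot N^{-5}(1+N^3)M$. Hence $M\le2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $(\mu_k,\phi_k)$ be the hydrodynamic state at $(x,t)$, and define
\[
S=\{j\in\I:\phi_1^{j/N}(\lambda_j)>\phi_1(\lambda_j)\}.
\]
On the half-line, Proposition \ref{exist}(c) shows that $-j\in S$ if and only if $\phi_1^{j/N}(\lambda_j)<\phi_1(-x,t;\lambda_j)$. Since $x\ge0$, Proposition \ref{exist}(b) then gives $j\notin S$. So $S$ is admissible. By \eqref{mu1} and \eqref{null}, $\frac1N\sum_{j\in S}\delta_{\lambda_j}\to\mu_1$. By (A1), the separation required in Lemma \ref{rh} holds with probability $1-o(1)$.

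Fix a realization and a subsequence as in Section 4, along which this separation also holds. By Proposition \ref{pol}(b), both $\hat\mu_2$ and $\mu_2$ satisfy \eqref{hyd} for $k=2$, with the same $\mu_1$. The proof of \eqref{mono} gives $\int\Gamma(\hat\mu_2-\mu_2)\,d(\hat\mu_2-\mu_2)\le0$. So $\hat\mu_2=\mu_2$.

At the point $(Nx,Nt)$, the relations \eqref{three} and \eqref{edge} now give
\begin{align*}
\frac1N\log r_j&\approx-2\eta(x+4\xi t)+(\phi_1^{j/N}-\Gamma\nu_1)-\Gamma(\mu_1-\mu_2)+\Gamma(\nu_1-\mu_1)\\
&=\phi_1^{j/N}-\phi_1 .
\end{align*}
By \eqref{null} and the definition of $S$, Lemma \ref{rh} applies with $|\mathcal E|=o(N)$. Put $\Psi=\bG\bG_S^{-1}$. Since $\det\Psi=1$, we have $1\le\|\Psi\|$ and $\|\Psi^{-1}\|\le\|\Psi\|^2$. So $\frac1N\log\|\Psi^{\pm1}\|\to0$ locally in measure, and uniformly on a large semicircle.

Now $\mathbf M=\Psi\binom{0}{G_S}$. Hence $\frac1N\log\|\mathbf M\|$ and $\frac1N\log\|\Lambda^2\mathbf M\|$ have the same limits in measure as $\frac1N\log\|G_S\|$ and $\frac1N\log|B_S|$. They are nonpositive and subharmonic, so they converge in $\Lloc$. This proves (a).

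The matrix $H(\bG)-H(\bG_S)$ is traceless, so by Lemma \ref{semi} its norm is $o(N)$. By \eqref{dress}, the integral of $qq^*$ over $[Nx,\infty)$ equals $4H(G_S)+o(N)$. The trace of $H(G_S)/N$ tends to $\int\eta\,d\mu_1$, and its traceless part is given by Proposition \ref{pol}(c). This proves (b). The limits do not depend on the subsequences chosen, so they hold in probability.
\end{proof}

\begin{coro}\label{bdry}
On the half-line, the following statements hold.

(a) Both species are reflected specularly: $\mu_k(0,t)+\tau_*\mu_k(0,t)=\nu_k$ for all $t$.

(b) The limits in Theorem \ref{main} do not depend on $U$.

(c) The limit of $\frac1N\int_0^\infty qq^*(x',Nt)\,dx'$ does not depend on $t$.
\end{coro}

\begin{proof}
Part (a) is Proposition \ref{exist}(c) at $x=0$. It shows that $\int\eta\,d\mu_1(0,t)$ is constant and that $\ell(0,t)=\ell^0$, which gives (c). By Proposition \ref{exist}(b) and \eqref{infty}, $\ell(x,t)\le\ell^0$ for $x\ge0$. So the label in Theorem \ref{main}(b) can be taken in $[0,1]$. Neither $h^s$ for $s\ge0$ nor the measures $\nu_{k,s}$ involve $U$. This gives (b).
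\end{proof}

For $U=\diag(1,-1)$, the off-diagonal entry of $\int_0^\infty qq^*$ is not a constant of motion, and a single reflection changes it in general. By (c), the net effect of order $N$ reflections is $o(N)$.

\begin{remark}
Suppose instead that all the $p_j$ are multiples of one vector, which on the half-line is an eigenvector of $U$, and that the $\lambda_j$ are distributed as before. Then $q$ solves the scalar focusing NLS equation, and $G_S=\diag(B_S,1)$ in a fixed basis. The relations \eqref{three} and \eqref{edge} hold with $\nu_2=\hat\mu_2=0$, by the argument given for the determinants. The proof above then yields Theorem \ref{main}(a), and the trace of (b), with $\mu_2=0$. This is a derivation of the equation of El and Kamchatnov.
\end{remark}

\section{Conclusion}

We have derived the kinetic equations of a dense Manakov gas from the equation of motion, on the line and on the half-line. The Yang-Baxter maps and reflection maps enter twice. Their algebraic structure gives the words $G_S$. Their symplectic property gives the estimate \eqref{super}, which is strong enough to hold far from equilibrium.

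Several questions remain open. For $n\ge3$ components we expect \eqref{kin} with $n$ species and the Cartan matrix of type $A_n$. Our proof does not give this, since Proposition \ref{pol}(b) uses that the polarization matrices are $2\times2$. For general slowly varying profiles we have proved the integrated form \eqref{hyd}, but not the differential form. The latter requires more regularity of the measures $\nu_{2,s}$. We have also not treated condensates, for which (A3) fails, or the rate of convergence.

\end{document}
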